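\documentclass[10pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\SPP}{\mathsf{SPP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\ph}{{}^p h}

\title[Specht modules and polynomial space]{Polynomial space and the failure of
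combinatorial rules for Specht modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We prove that decomposing the Specht module of an arbitrary diagram into
irreducibles is $\PSPACE$-complete. Thus the Littlewood--Richardson rule has no
extension to arbitrary diagrams, even with signs, unless $\SPP=\PSPACE$, which
would collapse the counting hierarchy. The same obstruction applies to the
characters of flagged Schur modules and their Demazure-atom expansions. We then
treat partition diagrams in positive characteristic. The decomposition numbers
of the symmetric groups, and the characters of the simple modules of the general
linear groups, have signed combinatorial rules uniform in the characteristic if
and only if $\SPP=\PSPACE$. A signed rule for the $p$-Kazhdan--Lusztig
polynomials of type $A$, for any one prime $p$, forces the same collapse.
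\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Every finite set of boxes in the plane determines a Specht module for a
symmetric group and a Schur module for a general linear group. For a skew shape
in characteristic zero, these modules are decomposed by the
Littlewood--Richardson rule. The search for a rule covering every diagram goes
back to James and Peel \cite{JP79}. Rules are known for Rothe diagrams, for
northwest and percentage-avoiding shapes, and for forests
\cite{KP04,Mag98,RS98,Liu12}; see \cite{Liu10} for the general problem. Key
polynomials entered the subject through the flagged versions of these modules
\cite{RS95}, and Reiner and Shimozono proposed that all flagged Schur modules
have Schubert filtrations \cite[Conjecture~32]{RS99}. Stembridge refuted that
proposal, as reported in \cite{Hod26}. Hodges has now disproved the related
conjecture that products of keys are atom positive, by evaluating a signed
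coefficient formula \cite{Hod26}. These counterexamples exclude particular
answers. They leave open whether arbitrary diagrams obey some other rule,
possibly one with signs.

A second decomposition problem is older. Over a field of characteristic $p$, the
composition factors of a Specht module are unknown even for partition diagrams.
Williamson showed that the answers predicted by James and Lusztig fail in the
expected ranges of primes \cite{Wil17a}. The correct answers can be expressed
through $p$-Kazhdan--Lusztig polynomials \cite{RW22}, but these are computed from
ranks of intersection forms, and no combinatorial formula for them is known.

In this paper, we show that neither problem has a combinatorial solution, with or
without signs, unless polynomial space collapses to a small counting class. Our
method is to construct multiplicities that are exactly the ranks of
exponentially large matrices describing the runs of a Turing machine.

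We begin with the definitions. A \emph{diagram} is a finite set
$D\subset\Z_{>0}^2$ of boxes, indexed by row and column. Let $r_D$ be the sum of
the permutations of $D$ preserving every row, and let $c_D$ be the signed sum of
those preserving every column. The \emph{Specht module} over a field $k$ is
$S^D=k[S_D]\,c_Dr_D$. For a partition $\lambda$ of $|D|$, let $m_\lambda(D)$ be
the multiplicity of $S^\lambda$ in $S^D$ over $\C$. In characteristic $p$, write
$D^\mu$ for the simple module indexed by a $p$-regular partition $\mu$, and write
$\Delta(\lambda)$ and $L(\lambda)$ for the Weyl and simple modules of a general
linear group of sufficiently large rank. All inputs are written in unary.

Following \cite{Pak24,PR24}, a function has a \emph{combinatorial rule} if it
lies in $\#\mathsf P$, that is, if it counts objects of polynomial size that can
be recognized in polynomial time. It has a \emph{signed rule} if it lies in the
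class $\GapP$ of differences of two such functions. This class is closed under
subtraction, uniform sums of exponentially many terms, and uniform products of
polynomially many terms \cite{FFK94}. It therefore includes the usual alternating
sums over tableaux, paths, and Weyl groups. The class $\SPP$ consists of the
languages whose indicator functions lie in $\GapP$. The equality $\SPP=\PSPACE$
would give $\oplus\mathsf P=\mathsf{PP}=\PSPACE$ and collapse the counting
hierarchy.

\begin{maintheorem}\label{thm:diagrams}
Computing $m_\lambda(D)$ is $\PSPACE$-complete under polynomial-time Turing
reductions, even when $\lambda$ is a rectangle. The function $m_\lambda(D)$ has a
signed rule if and only if $\SPP=\PSPACE$.
\end{maintheorem}

\begin{maintheorem}\label{thm:modular}
Each of the following functions of a prime $p$ and two partitions $\lambda,\mu$
has a signed rule if and only if $\SPP=\PSPACE$:
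\[
 [S^\lambda:D^\mu],\qquad [\Delta(\lambda):L(\mu)],\qquad \dim L(\mu)_\lambda .
\]
Moreover, if for some fixed prime $p$ the values $\ph_{y,z}(1)$ of the
$p$-Kazhdan--Lusztig polynomials of the symmetric groups have a signed rule, then
$\SPP=\PSPACE$.
\end{maintheorem}

\noindent The equivalences show that the complexity hypothesis cannot be
weakened. In the first assertion of Theorem~\ref{thm:modular}, the prime is part
of the input. We do not prove that assertion for a fixed prime.

\subsection{Flagged Schur modules and consequences}

Let $D_j$ be the set of rows occupied in column $j$ of $D$, and let $X$ be a
generic upper-triangular matrix. The \emph{flagged Schur module} of $D$ is
spanned by the products of minors $\prod_j\det X_{I_j,D_j}$. Give such a product
the weight $\prod_j\prod_{i\in I_j}x_i$, and let $\chi_D$ be the resulting
character. Key polynomials and Schubert polynomials are of this form
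\cite{RS95,KP04}. Write $[\mathcal A_c]f$ for the coefficient in $f$ of the
Demazure atom $\mathcal A_c$.

\begin{maincorollary}\label{cor:flagged}
Computing $[\mathcal A_c]\chi_D$ is $\PSPACE$-hard. Unless $\SPP=\PSPACE$,
neither the atom coefficients nor the monomial coefficients of $\chi_D$ have a
signed rule.
\end{maincorollary}

Thus the atom coefficients of products of keys, which lose positivity but keep a
signed formula \cite{Hod26}, are still far simpler than those of general flagged
Schur modules.

\subsection{Exact rank formulas}\label{sec:intro-ranks}

Both main theorems come from unconditional identities. Let $v_0,v_1$ be the
standard basis of $k^2$, and put $v_-=v_0-v_1$. For a word $a\in\{0,1,-\}^n$,
put $v_a=v_{a_1}\otimes\cdots\otimes v_{a_n}$. A \emph{pattern} is a word in
$\{0,1,-,*\}^n$. It \emph{generates} the words obtained by replacing each $*$
with $0$ or $1$. For a nonempty list $\Pi$ of patterns of a common length
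$n\ge2$, define
\begin{equation}\label{eq:WM}
 W(\Pi)=\Span\{v_a: a\text{ is generated by a pattern in }\Pi\},\qquad
 M(\Pi)=\sum_{w\in\Pi}\ \sum_{w\text{ generates }a}v_av_a^{\mathsf T}.
\end{equation}
Thus $M(\Pi)$ is a symmetric matrix of order $2^n$. Write $|\Pi|$ for the total
length of the list.

\begin{maintheorem}\label{thm:diagram-rank}
From $\Pi$ one can construct in polynomial time a diagram $D$ and a rectangular
partition $\lambda$ such that $m_\lambda(D)=\dim_\C W(\Pi)$.
\end{maintheorem}

Let $\Fl_N$ be the variety of complete flags in $\C^N$. For $x\in S_N$, let
$\mathcal E_x$ be the indecomposable parity sheaf with coefficients in $\F_p$ on
the corresponding Schubert variety \cite{JMW14}. Then $\ph_{y,z}(1)$ is the total
dimension of the stalk of $\mathcal E_z$ at $y$. For a generalized Bott--Samelson
map $\pi:Z\to\Fl_N$, let $m^p_x(\pi)$ be the number of indecomposable summands of
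$\pi_*\F_p$ that are shifts of $\mathcal E_x$.

\begin{maintheorem}\label{thm:parity-rank}
From $\Pi$ and a prime $p$ one can construct, in time polynomial in $|\Pi|$ and
$\log p$, a generalized Bott--Samelson map $\pi:Z\to\Fl_N$ and a permutation
$x\in S_N$ such that $m^p_x(\pi)=\rank_{\F_p}M(\Pi)$.
\end{maintheorem}

\subsection{Related work on combinatorial rules}

Kronecker and plethysm coefficients are $\#\mathsf P$-hard, but they have signed
rules \cite{BI08,FI20}. Pak and Robichaux give signed rules for many families of
structure constants \cite{PR24}. Ikenmeyer, Pak, and Panova prove that squared
characters of symmetric groups have no unsigned rule unless the polynomial
hierarchy collapses \cite{IPP24}; those numbers also have a signed rule. We know
of no earlier obstruction to signed rules for either problem considered here.

Section~\ref{sec:parity} builds on Williamson's construction of large torsion
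\cite{Wil17a,Wil17b}. He realizes numbers from Schubert calculus as intersection
forms of order one, using a new strand for each factor of an Euler class. Our
instruction \textsc{Link} is his device, adapted to partial flags. The new
ingredients are a reducible fibre, which produces forms of exponential order, and
a method for prescribing these forms modulo $p$. The reduction in
Section~\ref{sec:patterns} adapts standard arguments for subgraphs of hypercubes
and for succinct determinants \cite{GKMP09,GKP13}. Our encodings of sums by
matchings follow the approach of Valiant \cite{Val79}.

Section~\ref{sec:patterns} relates the ranks in \eqref{eq:WM} to polynomial
space. Section~\ref{sec:diagrams} proves Theorems~\ref{thm:diagram-rank}
and~\ref{thm:diagrams} and Corollary~\ref{cor:flagged}.
Section~\ref{sec:parity}, which is independent of Section~\ref{sec:diagrams},
proves Theorems~\ref{thm:parity-rank} and~\ref{thm:modular}.

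\section{Pattern ranks and polynomial space}\label{sec:patterns}

This section contains the complexity theory needed in the paper. We show that the
ranks in \eqref{eq:WM} decide every language in $\PSPACE$, and then record the
matching upper bounds. Write $\Pi+s$ for the list $\Pi$ with a pattern $s$
appended.

\begin{lemma}\label{lem:patterns}
Let $\mathcal L\in\PSPACE$. From an input one can construct in polynomial time a
list $\Pi$ and binary words $s,s'$ such that, over every field, both
\[
 \dim W(\Pi+s)-\dim W(\Pi)
\]
and
\[
 \bigl(\rank M(\Pi+s)-\rank M(\Pi)\bigr)\bigl(\rank M(\Pi+s')-\rank M(\Pi)\bigr)
\]
equal $1$ if the input lies in $\mathcal L$, and $0$ otherwise.
\end{lemma}

\begin{proof}
Decide $\mathcal L$ by a deterministic machine with one binary tape of polynomial
length, which ends in a unique accepting or a unique rejecting configuration.
Call a pair consisting of a state and a head position a \emph{control}. We may
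assume that every step changes the control.

We simulate the machine by changing one bit at a time. In addition to the tape,
use one marker bit for each control $q$, and one for each pair $\tau=(q,b)$ with
$q$ nonhalting and $b\in\{0,1\}$. Suppose that $q$ scans cell $h$ and, on reading
$b$, writes $b'$ and passes to $q'$. Introduce the following five rules.
\[
\begin{array}{lll}
 \text{set of markers that are on}&\text{tape condition}&\text{action}\\ \hline
 \{q\}&\text{cell $h$ holds }b&\text{turn on }\tau\\
 \{q,\tau\}&&\text{turn off }q\\
 \{\tau\}&\text{cell $h$ does not hold }b'&\text{flip cell }h\\
 \{\tau\}&\text{cell $h$ holds }b'&\text{turn on }q'\\
 \{\tau,q'\}&&\text{turn off }\tau
\end{array}
\]
At most one rule applies to any binary word. Join each word to its successor, if
it has one. In the resulting graph, a component containing a word without a
successor is a tree and contains only one such word. In particular, the accepting
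word and the rejecting word $t$ lie in two different trees. Let $s$ be the
initial word and $s'$ its successor.

For each rule, form the pattern having $-$ at the bit that changes, the
prescribed values at the other tested bits, and $*$ elsewhere. Let $\Pi$ consist
of these patterns and $t$. The generated vectors are $v_t$ and one vector
$\pm(v_c-v_{c'})$ for each edge $cc'$. Hence $v_s\in W(\Pi)$ exactly when $s$ and
$t$ lie in the same component. This proves the first assertion.

The matrix $M(\Pi)$ is the Laplacian of the graph with $1$ added to the diagonal
entry at $t$. Appending $s$ or $s'$ adds $1$ to a diagonal entry in the block of
the tree containing $s$. If the input is accepted, this block is the Laplacian of
a tree. By the matrix-tree theorem it has corank one over every field, and either
addition makes its determinant $1$. Both rank differences are then $1$. If the
input is rejected, the block has determinant $1$. Let $e$ be the distance from
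$s$ to $t$. After either addition, the block is a reduced Laplacian of a
connected graph with one cycle, and its determinant is the length of that cycle,
namely $e+2$ or $e+1$. These cannot both vanish in the field, so one of the rank
differences is $0$.
\end{proof}

\begin{lemma}\label{lem:upper}
The function $m_\lambda(D)$ and the three functions displayed in
Theorem~\ref{thm:modular} are computable in polynomial space. If $\SPP=\PSPACE$,
they have signed rules.
\end{lemma}

\begin{proof}
The rank of a matrix over $\mathbb Q$ or $\F_p$ is computable in polylogarithmic
space \cite{Mul87,Bor77}. Hence we can compute in polynomial space the rank of an
exponentially large matrix whose entries are computable in polynomial space.
After numbering the boxes of $D$ and $\lambda$, the multiplicity $m_\lambda(D)$
is the rank of the map $y\mapsto c_\lambda r_\lambda\,y\,c_Dr_D$ on the group
algebra. The module $L(\mu)$ is the image of the standard map from the divided
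power module of shape $\mu$, through the exterior power module of shape $\mu'$,
to the symmetric power module of shape $\mu$. So $\dim L(\mu)_\nu$ is also such a
rank. The Kostka numbers satisfy
\begin{equation}\label{eq:kostka}
 K_{\lambda\nu}=\sum_\mu[\Delta(\lambda):L(\mu)]\,\dim L(\mu)_\nu .
\end{equation}
The matrix $(\dim L(\mu)_\nu)$ is unitriangular in dominance order. Its inverse
is an alternating sum over chains, which have polynomial length. This computes
$[\Delta(\lambda):L(\mu)]$, and $[S^\lambda:D^\mu]=[\Delta(\lambda'):L(\mu')]$ by
\cite[Chapter~6]{Gre80}.

All four functions have values with polynomially many bits. If $\SPP=\PSPACE$,
the $i$th bit is a $\GapP$ function of $i$ and the input, and so the sum of the
bits with weights $2^i$ lies in $\GapP$.
\end{proof}

\section{Schur modules of arbitrary shape}\label{sec:diagrams}

In this section we work over $\C$. We express a rectangular multiplicity through
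a single determinant, and then choose the diagram so that this determinant is a
sum over perfect matchings.

\subsection{A determinant formula}

Let $V$ have dimension $m$, and attach a covector $\xi_i\in V^*$ to each row $i$
of $D$. The Schur module of $D$ is the space of polynomials in $\xi=(\xi_i)$
obtained by evaluating multilinear forms on the elements
$\bigwedge_{i\in D_j}\xi_i$, one for each column $j$. Suppose that
\begin{equation}\label{eq:balance}
 |D_j|\le m\ \text{ for all }j,\qquad \sum_j(m-|D_j|)=2m .
\end{equation}
Let $\lambda$ be the rectangle with $m$ rows and $|D|$ boxes. By Schur--Weyl
duality, $m_\lambda(D)$ is the dimension of the space of
$\mathrm{SL}(V)$-invariants in the Schur module.

Put $d_j=m-|D_j|$. A volume form identifies $\bigwedge_{i\in D_j}\xi_i$ with an
element $\omega_j\in\bigwedge^{d_j}V$. For generic $\xi$, this is a Pl\"ucker
vector of $U_j=\bigcap_{i\in D_j}\ker\xi_i$. For $z_j\in\C^2$, let
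$\omega_j\otimes z_j$ be the image of $\omega_j$ under the exterior power of the
map $u\mapsto u\otimes z_j$. Define
\[
 \theta(\xi,z)=\bigwedge_j(\omega_j\otimes z_j)\in
 \textstyle\bigwedge^{2m}(V\otimes\C^2)\cong\C .
\]
Up to a scalar depending only on $\xi$, this is the determinant of
$\bigoplus_jU_j\otimes z_j\to V\otimes\C^2$.

\begin{lemma}\label{lem:determinant}
The polynomials $\theta(\xi,\,\cdot\,)$, as $\xi$ ranges over any dense set, span
a space of dimension $m_\lambda(D)$.
\end{lemma}

\begin{proof}
By complete reducibility, the invariants in the Schur module come from invariant
multilinear forms on $\prod_j\bigwedge^{d_j}V$. By the first fundamental theorem
for $\mathrm{SL}(V)$, such forms are spanned by those that split each argument by
a coproduct $\bigwedge^{d_j}\to\bigwedge^{t_j}\otimes\bigwedge^{d_j-t_j}$, with
$\sum_jt_j=m$, and multiply the first and second parts into two determinants.
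Up to sign, these are the coefficients of the monomials in $z$ in $\theta$.
Hence $m_\lambda(D)$ is the dimension of the span of the polynomials
$\theta(\,\cdot\,,z)$. The lemma follows because the coefficient matrix of
$\theta$ has equal row and column ranks.
\end{proof}

\subsection{Diagrams from bipartite graphs}

Write $[z,z']$ for the determinant of two vectors in $\C^2$. Let $\Gamma$ be a
bipartite graph with parts $P,Q$ of equal size. Label each vertex $u$ by a vector
variable $z(u)$ taking values in $\C^2$, where different vertices may have the
same label. To each perfect matching associate the product of $[z(w),z(u)]$ over
its edges $uw$, with $u\in P$. Let $W(\Gamma)$ be the span of these polynomials.

\begin{proposition}\label{prop:matchings}
From $\Gamma$ one can construct in polynomial time a diagram $D$ and a rectangle
$\lambda$ with $m_\lambda(D)=\dim W(\Gamma)$.
\end{proposition}

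\begin{proof}
Put $m=|P|+|Q|$. The diagram has one row for each vertex and one row for each
edge of $\Gamma$. Its columns are as follows.
\begin{enumerate}[label=(\roman*)]
\item For each label, there is one column, consisting of the vertices that do not
carry this label.
\item For each $u\in P$, there are two equal columns. They consist of the edges
at $u$, together with the vertices that are neither equal nor adjacent to $u$.
\end{enumerate}
A column of the second kind has $m-1$ boxes. Each kind therefore contributes $m$
to the sum in \eqref{eq:balance}, and Lemma~\ref{lem:determinant} applies. Attach
to a column of the first kind its label, and attach new vector variables
$z'_u,z''_u$ to the two columns for $u$.

For generic $\xi$, the covectors of the vertex rows form a basis of $V^*$. Let
$(e_u)_{u\in P\cup Q}$ be the dual basis. The subspace $U_j$ of a column of the
first kind is spanned by the $e_u$ carrying its label. The two columns for
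$u\in P$ give the line spanned by a vector
\[
 \gamma_u=e_u+\sum_{w\text{ adjacent to }u}\gamma_{uw}e_w .
\]
This line is cut out by the covectors of the edges at $u$. These covectors are
not used for any other element of $P$, so the tuple $(\gamma_{uw})$ ranges over a
dense subset of the affine space indexed by the edges.

Up to a nonzero scalar, $\theta(\xi,z)$ is the determinant of the vectors
$e_u\otimes z(u)$ for $u\in P\cup Q$ and $\gamma_u\otimes z'_u$,
$\gamma_u\otimes z''_u$ for $u\in P$. For generic $z$, choose $z(u)^\dagger$ with
$[z(u),z(u)^\dagger]=1$. Replacing $z'_u,z''_u$ by $z(u),z(u)^\dagger$ extracts
the factor $[z'_u,z''_u]$. Now pass to the quotient by all the $e_u\otimes z(u)$,
with coordinates $e_w\otimes z\mapsto[z(w),z]$. The vectors
$\gamma_u\otimes z(u)^\dagger$ form an identity matrix in the coordinates indexed
by $P$, while the vectors $\gamma_u\otimes z(u)$ vanish in those coordinates.
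Thus $\theta(\xi,z)$ is a nonzero scalar multiple of
\[
 \prod_{u\in P}[z'_u,z''_u]\cdot
 \det\bigl(\gamma_{uw}[z(w),z(u)]\bigr)_{u\in P,\,w\in Q},
\]
where $\gamma_{uw}=0$ for nonadjacent vertices. Different perfect matchings
contribute different monomials in the $\gamma_{uw}$. As $\xi$ varies, the
determinants therefore span $W(\Gamma)$.
\end{proof}

\subsection{Proofs of the results on diagrams}

\begin{proof}[Proof of Theorem~\ref{thm:diagram-rank}]
Form a directed graph with a source, a sink, and $n$ layers. Layer $i$ has a node
$(w,i,a)$ for every $w\in\Pi$ and every letter $a\in\{0,1,-\}$ allowed by $w_i$.
Draw all arcs $(w,i,a)\to(w,i+1,a')$, all arcs from the source to layer $1$, and
all arcs from layer $n$ to the sink. The paths from source to sink spell exactly
the words generated by $\Pi$.

We turn this graph into a labelled bipartite graph $\Gamma$. The labels are
$z_1,\ldots,z_n,y_0,y_1,y_-$, and we put $z_{n+1}=y_1$. Replace each node
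$\alpha=(w,i,a)$ by a path $\alpha_1\alpha_2\alpha_3\alpha_4$ with labels
\[
 y_a,\quad y_b,\quad y_0,\quad z_{i+1},
\]
where $b$ is a letter different from $a$ and $0$. Attach incoming arcs to
$\alpha_1$ and outgoing arcs to $\alpha_4$. Label the source by $z_1$ and the
sink by $y_0$. One part of $\Gamma$ consists of the source and all
$\alpha_2,\alpha_4$.

At each node, a perfect matching either contains $\alpha_1\alpha_2$ and
$\alpha_3\alpha_4$, or contains $\alpha_2\alpha_3$ together with one incoming and
one outgoing arc. So perfect matchings correspond to paths from source to sink.
If layer $i$ has $n_i$ nodes, the product associated with a path spelling $a$ is
\begin{equation}\label{eq:path-product}
 \prod_{i=1}^n[y_0,z_{i+1}]^{n_i-1}\cdot\prod_{i=1}^n[z_i,y_{a_i}],
\end{equation}
multiplied by a sign and by brackets of distinct vectors among $y_0,y_1,y_-$.

All these products are $\mathrm{SL}_2$-invariant and have the same degree in each
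label. The orbit of $(v_0,v_1,v_-)$ under $\mathrm{SL}_2$ and separate rescalings
is dense. Hence the substitution $y_a=v_a$ is injective on $W(\Gamma)$. After
this substitution, the first product in \eqref{eq:path-product} is a common
nonzero factor, and the second is the image of $v_a$ under an isomorphism from
$(\C^2)^{\otimes n}$ to the multilinear forms in $z_1,\ldots,z_n$. Therefore
$\dim W(\Gamma)=\dim W(\Pi)$, and Proposition~\ref{prop:matchings} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagrams}]
By Lemma~\ref{lem:patterns} and Theorem~\ref{thm:diagram-rank}, the indicator
function of any language in $\PSPACE$ is a difference of two rectangular
multiplicities whose inputs are computable in polynomial time. This proves
hardness, and shows that a signed rule puts the language in $\SPP$.
Lemma~\ref{lem:upper} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flagged}]
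Let $\lambda$ be a rectangle with $m$ rows, and let $D'$ be obtained by moving
$D$ down $m$ rows. The first $m$ rows of $X$ are generic in the columns used by
$D'$. Hence
\[
 \chi_{D'}(x_1,\ldots,x_m,0,0,\ldots)=\sum_\mu m_\mu(D)\,s_\mu(x_1,\ldots,x_m).
\]
An atom $\mathcal A_c$ is divisible by $x_i$ whenever $c_i>0$, and is unchanged
when zeros are appended to $c$. Also $s_\mu$ is the sum of the atoms indexed by
the rearrangements of $\mu$ \cite{Mas09}. It follows that
\[
 m_\lambda(D)=[\mathcal A_\lambda]\chi_{D'}
 =[x^\lambda]\,\chi_{D'}\prod_{1\le i<j\le m}(1-x_j/x_i).
\]
Both assertions now follow from the proof of Theorem~\ref{thm:diagrams}.
\end{proof}

\section{Parity sheaves and decomposition numbers}\label{sec:parity}

We now realize $M(\Pi)$ as an intersection form. We first introduce a way of
writing Bott--Samelson maps in which the relevant fibre can be read off directly.
We then construct a fibre that produces the three vectors $v_0,v_1,v_-$, and show
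how to prescribe the coefficient of each $v_av_a^{\mathsf T}$ modulo $p$.

\subsection{Programs and intersection forms}

Let $E_i=\Span(e_1,\ldots,e_i)\subseteq\C^N$. Starting from this flag, perform a
fixed sequence of steps. Each step either forgets one subspace, or chooses a new
subspace of prescribed dimension between two consecutive ones. Suppose that the
last flag is complete. The variety $Z$ of all such choices is smooth and
projective, and the last flag defines a \emph{generalized Bott--Samelson map}
$\pi:Z\to\Fl_N$.

For $x=(k_1,\ldots,k_N)\in S_N$, let $\Omega_x$ be the opposite Schubert cell
through the coordinate flag $x$. It consists of the flags
\begin{equation}\label{eq:slice}
 F_i=\Span(e_{k_1}+u_1,\ldots,e_{k_i}+u_i),\qquad
 u_i\in\Span\{e_k:k>k_i,\ k\ne k_1,\ldots,k_{i-1}\}.
\end{equation}
We use the following results of Juteau, Mautner, and Williamson
\cite[Theorem~3.13 and \S4.1]{JMW14}; see also \cite{Wil17b}. The fibres of $\pi$
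have no odd cohomology, and $\pi_*\F_p$ is a direct sum of shifts of the sheaves
$\mathcal E_z$. The variety $Y=\pi^{-1}(\Omega_x)$ is smooth, and $m^p_x(\pi)$ is
the rank of the pairing on $H_*(\pi^{-1}(x);\F_p)$ given by intersection numbers
in $Y$. In particular,
\begin{equation}\label{eq:jmw}
 \text{if }\dim Y=2\dim\pi^{-1}(x),\quad\text{then}\quad
 m^p_x(\pi)=\rank_{\F_p}(Z_q\cdot Z_{q'}),
\end{equation}
where the $Z_q$ are the irreducible components of $\pi^{-1}(x)$ of largest
dimension.

\begin{definition}\label{def:program}
A \emph{register} is a vector space $V$ with a basis ordered by age and a partial
flag $U_1\subset U_2\subset\cdots\subseteq V$. A \emph{program} is a sequence of
the following instructions, beginning and ending with $V=0$.
\begin{enumerate}[label=(\roman*)]
\item \textsc{Push} adjoins a new basis vector $e$ and replaces the flag by
$\C e\subset\C e+U_1\subset\C e+U_2\subset\cdots$.
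\item \textsc{Forget} removes a specified subspace from the flag.
\item \textsc{Choose} inserts an arbitrary subspace of a specified dimension.
\item \textsc{Pop}$(e)$, for a basis vector $e$, requires that $U_1=\C(e+u)$ with
$u$ in the span of the basis vectors older than $e$. It replaces $V$ and its flag
by their quotients by $U_1$. The images of the other basis vectors form the new
basis.
\end{enumerate}
A \emph{run} is a sequence of choices satisfying the requirement of every
\textsc{Pop}. The run is \emph{central} if all the vectors $u$ are zero.
\end{definition}

\begin{lemma}\label{lem:program}
From a program with $N$ pushes one can construct in polynomial time
$\pi:Z\to\Fl_N$ and $x\in S_N$ such that $Y=\pi^{-1}(\Omega_x)$ is the variety of
runs and $\pi^{-1}(x)$ is the variety of central runs.
\end{lemma}

\begin{proof}
Name the pushed vectors $e_N,e_{N-1},\ldots,e_1$ in order, and let
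$e_{k_1},\ldots,e_{k_N}$ be the order in which they are popped. This defines $x$.
After $N-h$ pushes and $j$ pops, the flag in $\C^N$ will have the form
\[
 E_1\subset\cdots\subset E_h=J_0\subset J_1\subset\cdots\subset J_j
 \subset\widetilde U_1\subset\widetilde U_2\subset\cdots,\qquad \dim J_i=h+i,
\]
and the register will be $\C^N/J_j$ with the flag $\widetilde U_i/J_j$.
\textsc{Forget} and \textsc{Choose} are steps on the $\widetilde U_i$.
\textsc{Pop} renames $\widetilde U_1$ as $J_{j+1}$. For \textsc{Push}, put
$J'_0=E_{h-1}$, and for $i=1,\ldots,j$ forget $J_{i-1}$ and choose $J'_i$
strictly between $J'_{i-1}$ and $J_i$. The subspace $J_j$ then becomes the first
subspace of the register. These steps define $\pi$, and the final values of the
$J_i$ form the last flag $F$.

Suppose that $F\in\Omega_x$. Since $J'_i\subset J_i$, at every stage $J_i$
contains both $E_h$ and $F_i$. The vectors popped so far have indices greater than
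$h$, so $E_h\cap F_i=0$ by \eqref{eq:slice}. Hence $J_i=E_h+F_i$. Conversely,
these values satisfy the incidences required by each \textsc{Push}. It follows
from \eqref{eq:slice} that the vectors pushed but not yet popped form a basis of
$\C^N/J_j$, and that \textsc{Push} acts as in Definition~\ref{def:program}. The
only remaining conditions say that $U_1=\C(e_{k_i}+u_i)$ at the $i$th pop, with
$u_i$ as in \eqref{eq:slice}. These are the conditions defining a run, and $F=x$
exactly when every $u_i$ vanishes.
\end{proof}

Let \textsc{Link} be the following sequence: push $e$, forget $\C e$, choose a
line, and pop $e$. The chosen line must be $\C(e+u)$ with $u\in U_1$, and the
register afterwards is the same as before. Thus \textsc{Link} replaces the
variety of partial runs by the total space of the vector bundle $U_1$ over it.
Central runs lie in the zero section.

\subsection{A reducible fibre}\label{sec:site}

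The following sequence of instructions will be called a \emph{site}. Push
$f_5,f_4,f_3,f_2,f_1$ in this order, and write $L_j=\Span(f_1,\ldots,f_j)$,
$G_0=L_0=0$, $G_4=L_4$, and $H_5=L_5$. For $j=3,2,1$, forget $L_j$ and choose
$G_j$ with $L_{j-1}\subset G_j\subset G_{j+1}$. Perform one \textsc{Link}. For
$j=4,3,2,1$, forget $G_j$ and choose $H_j$ with
$G_{j-1}\subset H_j\subset H_{j+1}$. Finally, pop $f_4$.

The choices of the $G_j$ and $H_j$ form a tower $\widehat X$ of seven
$\PP^1$-bundles. Since $H_1\subset L_5$, the last instruction restricts us to
\[
 X=\{H_1=\C(f_4+tf_5)\text{ for some }t\in\C\}\subset\widehat X .
\]
A site therefore multiplies the variety of partial runs by the total space of the
line bundle $G_1$ over $X$. It places a copy of $\C^4=L_5/H_1$, with the complete
flag $H_2/H_1\subset H_3/H_1\subset H_4/H_1$, in front of the old register.

Let $\phi:X\to\Fl_4$ record this flag. Let $C_0,C_1,C_-\subset\Fl_4$ be Schubert
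lines on which, respectively, only the first, second, or third subspace moves.
Put $X_j=\{H_j=G_j\}\subset X$ for $1\le j\le4$. Let
$\delta_1,\ldots,\delta_4$ be the standard basis of $\Z^4$, and define
$\iota:\Z^2\to\Z^4$ by $\iota v_0=\delta_3-\delta_4$ and
$\iota v_1=\delta_2-\delta_4$. Then $\iota v_-=\delta_3-\delta_2$, and $\iota$ is
injective modulo every prime.

\begin{lemma}\label{lem:site}
The variety $X$ is smooth of dimension four. The divisor of $t$ is
$X_1+X_2+X_3+X_4$, and each $X_j$ is irreducible and projective. The classes
\[
 I_{jk}=\phi_*\bigl(c_1(G_1)\,c_1(\mathcal O(X_j))\cap[X_k]\bigr)\in H_2(\Fl_4;\Z)
\]
form the matrix
\begin{equation}\label{eq:site}
 I=\sum_{a\in\{0,1,-\}}(\iota v_a)(\iota v_a)^{\mathsf T}\,[C_a].
\end{equation}
\end{lemma}

\begin{proof}
The divisors $\widehat X_j=\{H_j=G_j\}$ of $\widehat X$ come from sections of
the $\PP^1$-bundles. They are irreducible, have normal crossings, and are stable
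under the Borel subgroup of $\mathrm{GL}(L_5)$ fixing the flag $L_\bullet$. The
affine line $\{\C(f_4+tf_5)\}$ is transverse to every orbit of this group in
$\PP(L_5)$. So $X$ is smooth of dimension four, and the $X_j$ are smooth divisors
meeting transversally. The function $t$ is the composite
\[
 H_1\to H_2/G_1\to H_3/G_2\to H_4/G_3\to H_5/G_4,
\]
whose $j$th arrow vanishes to first order exactly along $X_j$. This gives the
divisor of $t$. It also shows that $X_j$ is the fibre of
$H_1:\widehat X_j\to\PP(L_4)$ over $\C f_4$. This point lies in the open orbit
and has connected stabilizer, so $X_j$ is irreducible. It is nonempty because it
contains the point with $G_i=H_i=L_{i-1}+\C f_4$ for all $i$.

Write $\ell=\C f_4$. On $X_j$ we have $\ell\subseteq G_j$, and hence
$G_i=L_{i-1}+\ell$ for all $i\ge j$. In particular, $G_1$ is trivial on $X_1$, so
$I_{1k}=I_{k1}=0$. The remaining double intersections are as follows.
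\begin{enumerate}[label=(\roman*)]
\item On $X_2\cap X_3$, the only choices are $G_1\subset G_2$ and
$G_3\subset H_4\subset L_5$. They form $\PP^1\times\PP^1$. Fixing $G_1$ leaves a
curve of class $[C_-]$.
\item On $X_2\cap X_4$, the only choices are $G_1\subset G_2$ and
$G_2\subset H_3\subset L_4$. Fixing $G_1$ leaves a curve of class $[C_1]$.
\item On $X_3\cap X_4$, the subspaces $H_3=G_3$ and $H_4$ are fixed. We choose
$G_1\subset G_3$, together with planes $G_2\supseteq G_1+L_1$ and
$H_2\supseteq G_1+\ell$ in $G_3$. This is the blow-up of $\PP(G_3)$ at $L_1$ and
$\ell$. As $G_1$ traverses a general line, $H_2$ traverses the pencil through
$\ell$ once, giving the class $[C_0]$.
\end{enumerate}
Since $c_1(G_1)$ is the negative of the hyperplane class, we get
$I_{23}=-[C_-]$, $I_{24}=-[C_1]$, and $I_{34}=-[C_0]$, and likewise for the
transposed entries. These are the off-diagonal entries in \eqref{eq:site}. On
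both sides of \eqref{eq:site} every column sums to zero, on the left because
$\sum_jX_j$ is principal. So the diagonal entries also agree.
\end{proof}

\subsection{Prescribing intersection numbers modulo \texorpdfstring{$p$}{p}}

The instructions act on the homology of the partial flag variety of the register.
We let \textsc{Push} and \textsc{Forget} act by pushforward, \textsc{Choose} by
pullback, and \textsc{Link} by cap product with the Euler class of $U_1$. The
\emph{cost} of a sequence of these instructions is the amount by which it lowers
complex dimension. It equals the total rank of the links minus the total relative
dimension of the choices. All signs $\pm$ below depend only on the instructions.

Let $B=(\PP^1)^d$, with hyperplane classes $\varepsilon_1,\ldots,\varepsilon_d$.
For $\ell=\sum_kb_k\varepsilon_k$, put
\[
 \ell^{(2)}=\ell^2/2=\sum_{k<l}b_kb_l\,\varepsilon_k\varepsilon_l .
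\]
Modulo $p$, this class depends only on $\ell$ modulo $p$, even if $p=2$. Say that
a vector bundle $U$ on $B$ has \emph{type} $\ell$ if
$c(U)=\prod_k(1-b_k\varepsilon_k)$. Since $\varepsilon_k^2=0$, types add in exact
sequences.

Consider a flag $\Xi=(U_1\subset U_2\subset\cdots\subseteq V)$ of subbundles of
the trivial bundle $V$ on $B$, viewed as a map to the flag variety. Suppose that
$U_j$ has rank $r_j$ and type $\ell_j$. With $r_0=0$, call $r_j-r_{j-1}$ the
\emph{gap} of $U_j$. We allow $U_j=V$.

\begin{lemma}\label{lem:moves}
Let $\alpha\in H_*(B;\Z)$. There are sequences of $O(\dim V)$ instructions,
depending only on the ranks and on the parameters $j,g$ below, with the following
effects.
\begin{enumerate}[label=(\alph*)]
\item Let $d\le g\le r_j-r_{j-1}-d$. The \emph{transfer of rank $g$ from $U_j$}
has cost zero and sends $\Xi_*\alpha$ to $\pm\Xi'_*\alpha$, where
\[
 \Xi'=(K\subset U_1\oplus K\subset\cdots\subset U_{j-1}\oplus K
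 \subset U_j\subset\cdots)
\]
and $K$ has rank $g$ and type $\ell_j$.
\item If $r_1\ge2$, there is a sequence of cost two sending $\Xi_*\alpha$ to
$\pm\Xi_*(\ell_1^{(2)}\cap\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), put $U'_j=U_j$. For $i=j-1,\ldots,1$, choose $U'_i$ of rank $r_i+g$
between $U_i$ and $U'_{i+1}$, and forget $U_i$. Choose $K\subset U'_1$ of rank
$g$, and perform $r_j-g$ links. The choices form a tower of Grassmann bundles
$\widetilde B\to B$ of relative dimension $g(r_j-g)$, so the cost is zero.

Up to sign, the links multiply by the Euler class of
$\operatorname{Hom}(K,\C^{r_j-g})$. This bundle is generated by the linear maps
$\psi:V\to\C^{r_j-g}$. For general $\psi$, the zero scheme of the corresponding
section is smooth and represents the Euler class. At a given point of $B$, the
maps that are not surjective on $U_j$ have codimension $g+1>d$. If $j>1$, those
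that are not injective on $U_{j-1}$ have codimension $r_j-g-r_{j-1}+1>d$. A
general $\psi$ is therefore surjective on $U_j$ and injective on $U_{j-1}$ at
every point of $B$. On the zero scheme we must then have $K=\ker(\psi|_{U_j})$
and $U'_i=U_i\oplus K$. So the zero scheme is a section of $\widetilde B\to B$.
Finally, $U_j/K$ is trivial, so $K$ has type $\ell_j$.

For (b), choose a line $K\subset U_1$, perform $r_1+1$ links, and forget $K$. The
pushforward of $c_1(K^*)^{r_1+1}$ to $B$ is the degree-two part of $1/c(U_1)$,
which is $\ell_1^{(2)}$.
\end{proof}

Suppose now that a program has begun with $n$ sites, so that the flag of the
register lies in $\Fl_4^n$. For $a\in\{0,1,-\}^n$, put
$C_a=C_{a_1}\times\cdots\times C_{a_n}$. Fix an even integer $d\ge n$. Let
$\Lambda$ be the free abelian group on the symbols $\omega_{i,b}$, for
$1\le i\le n$ and $b\in\{0,1,-\}$, and on $d-n$ \emph{auxiliary} symbols
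$\varepsilon_{n+1},\ldots,\varepsilon_d$. For $\ell\in\Lambda$, define
$\ell|_a\in H^2(B)$ by replacing $\omega_{i,b}$ with $\varepsilon_i$ if $b=a_i$,
and with $0$ otherwise.

\begin{proposition}\label{prop:prescribe}
Given $\ell_1,\ldots,\ell_{d/2}\in\Lambda/p\Lambda$, one can construct in time
polynomial in $d$ and $\log p$ a sequence of \textsc{Push}, \textsc{Forget},
\textsc{Choose}, and \textsc{Link} instructions with the following properties.
It has cost $n$, it ends by forgetting every proper subspace, and the functional
$\Phi:H_{2n}(\Fl_4^n;\Z)\to\Z$ that it defines satisfies
\[
 \Phi[C_a]\equiv\pm\int_B\prod_{k=1}^{d/2}(\ell_k|_a)^{(2)}\pmod p
 \qquad\text{for every }a\in\{0,1,-\}^n,
\]
with a sign independent of $a$.
\end{proposition}

\begin{proof}
Put $m=\rank\Lambda$, $\tau=\lceil\log_2p\rceil$, $T=dm\tau$, and $R=(T+3)d$.
For each auxiliary symbol, push two vectors, forget the first line, and choose a
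line. Then push $(m+1)R+d$ further vectors. Forget all subspaces except the three
coming from each site and the one chosen for each auxiliary symbol. These
instructions have cost $n-d$. They send $[C_a]$ to $\Xi_*[B]$, where $\Xi$ is a
flag of $m$ subbundles whose types are the restrictions to $a$ of the $m$
symbols. From now on we record types as elements of $\Lambda$, so that one
description applies to every $a$.

We first create large gaps. Take the $m$ original subspaces in increasing order.
Make a transfer of rank $R$ from each one, and then forget it. Finish with a
transfer of rank $R$ from $V$. The extra pushes ensure that all these transfers
are allowed. We obtain a flag
\[
 A\subset S_1\subset\cdots\subset S_m
\]
with all gaps equal to $R$. The types $\sigma_1,\ldots,\sigma_m$ of the $S_j$ are
partial sums of the ordered symbols and form a basis of $\Lambda$. Write $\eta$
for the type of $A$.

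We use two moves. To \emph{add $\sigma_j$}, make a transfer of rank $d$ from
$S_j$ and forget $K$. This adds $\sigma_j$ to each of
$\eta,\sigma_1,\ldots,\sigma_{j-1}$, so the $\sigma_i$ remain a basis. To
\emph{double}, let $r$ be the rank of $A$, and make transfers from $A$ of ranks
$r-2d$ and $d$, in this order. The flag now begins with
$K'\subset K\oplus K'\subset A$. Forget $K'$ and $A$, and take $K\oplus K'$ as
the new $A$. It has rank $r-d$ and type $2\eta$. Both moves are allowed when all
gaps are at least $3d$, and neither lowers a gap by more than $d$. We may
therefore make any $T$ moves.

We can give $\eta$ any prescribed value modulo $p$ in at most $2m\tau$ moves.
Suppose that $p$ is odd. For $j=1,\ldots,m$ in turn, perform $\tau$ rounds, each
consisting of a doubling and an optional addition of $\sigma_j$. This replaces
$\eta$ by $2^\tau\eta+b_j\sigma_j$ for any chosen $0\le b_j<2^\tau$. No
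$\sigma_j$ changes until after its own turn. The result is
\[
 2^{\tau m}\eta+\sum_{j=1}^m2^{\tau(m-j)}b_j\sigma_j ,
\]
and suitable $b_j$ can be found by linear algebra over $\F_p$. If $p=2$, one
optional addition for each $j$ suffices.

For $k=1,\ldots,d/2$, arrange that $\eta\equiv\ell_k$ modulo $p$ and apply
Lemma~\ref{lem:moves}(b). This uses at most $T$ moves and has cost $d$. Finally,
forget every proper subspace. The total cost is $n$, and Lemma~\ref{lem:moves}
gives the stated value of $\Phi[C_a]$. The dimension of the register and the
number of instructions are polynomial in $d$ and $\log p$.
\end{proof}

\subsection{Proof of the parity rank formula}

\begin{proof}[Proof of Theorem~\ref{thm:parity-rank}]
Let $\Pi=(w^1,\ldots,w^r)$, and let $N(a)$ be the number of its patterns that
generate $a$. We first write $N(a)$ in the form required by
Proposition~\ref{prop:prescribe}. Put $\beta_{s,i}=\omega_{i,0}+\omega_{i,1}$ if
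$w^s_i=*$, and $\beta_{s,i}=\omega_{i,w^s_i}$ otherwise. Then
\begin{equation}\label{eq:count}
 \sum_{s=1}^r\prod_{i=1}^n\beta_{s,i}|_a=N(a)\,\varepsilon_1\cdots\varepsilon_n .
\end{equation}
For $1\le i\le n$, take auxiliary symbols $u_{s,i},y_{s,i},y'_{s,i}$ for
$1\le s\le r$, and $g_{s,i}$ for $1\le s<r$. Thus $d=4rn$. Set
$g_{0,i}=g_{r,i}=0$, $u_{s,n+1}=u_{s,1}$, and $\gamma_{s,i}=g_{s-1,i}+g_{s,i}$.
Suppressing restriction to $a$, consider the product of $d/2$ factors
\begin{equation}\label{eq:product}
 \prod_{s=1}^r\prod_{i=1}^n
 (u_{s,i}-\beta_{s,i}+y_{s,i}+y'_{s,i})^{(2)}\,
 (u_{s,i+1}+\gamma_{s,i}+y_{s,i}-y'_{s,i})^{(2)} .
\end{equation}

We integrate one group of symbols at a time. If $\ell,\ell'$ do not involve
$y,y'$, then the coefficient of $yy'$ in $(\ell+y+y')^{(2)}(\ell'+y-y')^{(2)}$ is
$\ell'^{(2)}-\ell^{(2)}$. The pair of factors indexed by $(s,i)$ thus contributes
$\beta_{s,i}u_{s,i}+\gamma_{s,i}u_{s,i+1}$, plus terms involving no $u$. For
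fixed $s$, the coefficient of $u_{s,1}\cdots u_{s,n}$ in the product of these
expressions is
\[
 \prod_{i=1}^n\beta_{s,i}+\prod_{i=1}^n\gamma_{s,i}.
\]
To obtain every $g_{s,i}$ once, we must take the first term for exactly one value
of $s$. For that value and each $i$, the coefficient of
$g_{1,i}\cdots g_{r-1,i}$ in $\prod_{s'\ne s}\gamma_{s',i}$ is $1$. By
\eqref{eq:count}, the integral of \eqref{eq:product} is $N(a)$.

Our program consists of $n$ sites, followed by the sequence given by
Proposition~\ref{prop:prescribe} for \eqref{eq:product}. It then empties the
register by repeatedly choosing a line and popping the oldest basis vector. These
last lines are forced, so they do not change the variety of runs. Let
$\pi,x,Y$ be given by Lemma~\ref{lem:program}.

Let $\kappa$ be the total relative dimension of the choices, and $\rho$ the total
rank of the links, in the sequence from Proposition~\ref{prop:prescribe}. Then
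$\rho-\kappa=n$. Since links do not change the register, $Y$ is the total space
of a vector bundle $\mathcal N$ over a tower of Grassmann bundles $Y'\to X^n$ of
relative dimension $\kappa$. Here $\mathcal N$ is the sum of the bundles of all
links, including those in the sites, so it has rank $n+\rho$. The central runs
form the part of the zero section on which all $n$ functions $t$ vanish. By
Lemma~\ref{lem:site}, the irreducible components of $\pi^{-1}(x)$ are the
preimages $Z_q\subset Y'$ of $X_{q_1}\times\cdots\times X_{q_n}$, for
$q\in\{1,2,3,4\}^n$. They have dimension $3n+\kappa$, while
\[
 \dim Y=4n+\kappa+n+\rho=2(3n+\kappa).
\]
Hence \eqref{eq:jmw} applies.

By the self-intersection formula for the zero section,
\[
 Z_q\cdot Z_{q'}=\int_{Z_{q'}}e(\mathcal N)\prod_{i=1}^nc_1(\mathcal O(X_{q_i}))
 =\Phi\bigl(I_{q_1q'_1}\times\cdots\times I_{q_nq'_n}\bigr),
\]
where the $i$th divisor is pulled back from the $i$th copy of $X$. The second
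equality follows from the projection formula, because the tower and the later
links are pulled back along $\phi^n:X^n\to\Fl_4^n$. By \eqref{eq:site}, the
intersection matrix is therefore
\[
 \sum_{a\in\{0,1,-\}^n}\Phi[C_a]\,
 (\iota^{\otimes n}v_a)(\iota^{\otimes n}v_a)^{\mathsf T}
 \equiv\pm\,\iota^{\otimes n}M(\Pi)\,(\iota^{\otimes n})^{\mathsf T}\pmod p .
\]
Since $\iota$ is injective modulo $p$, this matrix has the same rank as $M(\Pi)$.
\end{proof}

\subsection{Proof of the result on decomposition numbers}

We use two comparison theorems. Let $\varrho_N=(N-1,\ldots,1,0)$. For $p>N$ and
$y,z\in S_N$, Soergel's theorem \cite{Soe00} states, in the language of parity
sheaves, that
\begin{equation}\label{eq:soergel}
 \ph_{y,z}(1)=\bigl[\Delta\bigl((p-1)\varrho_N+y\varrho_N\bigr):
 L\bigl((p-1)\varrho_N+z\varrho_N\bigr)\bigr].
\end{equation}
For partitions $\lambda,\mu$ of $r$, Erdmann's theorem \cite{Erd96} states that
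\begin{equation}\label{eq:erdmann}
 [\Delta(\lambda):L(\mu)]
 =\bigl[S^{p\lambda'+(p-1)\varrho_r}:D^{p\mu'+(p-1)\varrho_r}\bigr].
\end{equation}
The partitions on the right have sizes polynomial in $p,N$ and in $p,r$,
respectively.

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
For a generalized Bott--Samelson map $\pi$, let $f_\pi(y)$ be the number of
torus-fixed points in $\pi^{-1}(y)$. These are sequences of coordinate flags, so
$f_\pi(y)$ is a $\#\mathsf P$ function of $\pi$ and $y$. It is the Euler
characteristic of the fibre, and hence the total dimension of its cohomology.
Taking stalks of $\pi_*\F_p$ gives
$f_\pi(y)=\sum_{z\ge y}\ph_{y,z}(1)\,m^p_z(\pi)$. This system is unitriangular in
Bruhat order, so
\begin{equation}\label{eq:inversion}
 m^p_x(\pi)=\sum_{x=z_0<z_1<\cdots<z_k}(-1)^k\,
 \ph_{z_0,z_1}(1)\cdots\ph_{z_{k-1},z_k}(1)\,f_\pi(z_k).
\end{equation}
Every chain has $k\le\binom N2$.

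Suppose that $\ph_{y,z}(1)$ has a signed rule for a fixed prime $p$. By
\eqref{eq:inversion} and the closure properties of $\GapP$, so does
$m^p_x(\pi)$. Theorem~\ref{thm:parity-rank} then gives a signed rule for
$\rank_{\F_p}M(\Pi)$. By Lemma~\ref{lem:patterns}, every language in $\PSPACE$
lies in $\SPP$.

Suppose instead that $[\Delta(\lambda):L(\mu)]$ has a signed rule. The integer
$N$ in Theorem~\ref{thm:parity-rank} is bounded by a fixed polynomial in $|\Pi|$
and $\log p$. We can therefore find in polynomial time a prime $p$, polynomially
bounded in $|\Pi|$, such that $p>N$ for each of the three lists in
Lemma~\ref{lem:patterns}. For this prime, \eqref{eq:soergel} gives a signed rule
for every factor in \eqref{eq:inversion}, and the same argument yields
$\SPP=\PSPACE$.

A signed rule for $[S^\lambda:D^\mu]$ gives one for $[\Delta(\lambda):L(\mu)]$ by
\eqref{eq:erdmann}. So does a signed rule for the weight multiplicities of simple
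modules, by inverting \eqref{eq:kostka} along chains. The converse implications
are Lemma~\ref{lem:upper}.
\end{proof}

\end{document}
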